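# Orthogonal Range Reporting with One Logarithm per Two Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Since the introduction of range trees, the best query times for orthogonal range reporting in $\mathbb R^d$ with near-linear space have had the form $\log^{d-O(1)}n+k$, where $k$ is the output size. We halve the exponent. For every fixed $d\ge4$ we give a pointer machine structure with $n\log^{O(1)}n$ space and query time

$$O\big(\log n\,(\log n/\log\log n)^{\lfloor d/2\rfloor-2}+k\big).$$

This matches the lower bound of Afshani, Arge and Larsen, and so determines the query complexity in every fixed dimension. In dimensions four and five the time is $O(\log n+k)$. We also halve the exponent in the word RAM query time and in the space needed for dominance reporting. Finally, we compute the maxima of $n$ points in time $n\log^{\lfloor d/2\rfloor-1+o(1)}n$, which improves the previous $O(n\log^{d-3}n)$ for all $d\ge5$. The common tool is a k-d tree in which every axis-parallel line meets only polylogarithmically many cells.

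## 1. Introduction

In *orthogonal range reporting* we store $n$ points of $\mathbb R^d$ so that the $k$ points in a query box can be listed quickly. *Dominance reporting* is the special case that asks for all points $p\le q$, where the order is coordinatewise.

Goodrich and Strash [17] introduced priority range trees to avoid treating a point's priority as one more dimension, since an added dimension costs a logarithmic slowdown or more space. We address the underlying question: how much does a dimension really cost?

Throughout, $d$ is a constant, logarithms are binary, and

$$r=\lfloor d/2\rfloor-1,\qquad L=\frac{\log n}{\log\log n},\qquad \Lambda=\log n\,(\log\log n)^2 .$$

### Previous results

The query bounds below are for space $n\log^{O(1)}n$.

**Pointer machine.** For $d\le3$ the optimal time $O(\log n+k)$ is known [1]. For $d\ge4$, range trees [5] were improved by Afshani, Arge and Larsen [2, 3, 4]. Nekrich and Rahul [21] then obtained $O(\log^{d-3}n\log\log n+k)$. Whether $O(\log n+k)$ is possible for $d=4$ was an explicit open problem [4, 21].

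The best lower bound is from [4]. A pointer machine structure of size $nh$ that reports which of $n$ boxes in $\mathbb R^D$ contain a query point needs time $\Omega(\log n(\log n/\log h)^{D-2}+k)$. That problem reduces to dominance in $\mathbb R^{2D}$: replace each side $[\alpha,\beta]$ by $(\alpha,-\beta)$ and each query coordinate $x$ by $(x,-x)$. Reporting in $\mathbb R^d$ therefore needs time

$$\Omega\big(\log n\,(\log n/\log h)^{r-1}+k\big).\tag{1}$$

The exponents in the upper and lower bounds thus differed by a factor of about two.

The same gap existed for the space of dominance reporting with query time $\log^{O(1)}n+O(k)$. The upper bound was $O(nL^{d-3})$ [2]. Chazelle's $\Omega(nL^{D-1})$ bound for box queries in $\mathbb R^D$ [11] gives $\Omega(nL^r)$ by the analogous reduction.

**Word RAM.** Chan, Larsen and Pătraşcu [9] obtained query time $O(L^{d-3}\log\log n+k)$. Nekrich [20] obtained $O(L+k)$ for $d=4$, which range trees extend to $O(L^{d-3}+k)$. For $d\ge4$ and words of $O(\log n)$ bits, time $\Omega(L)$ is necessary [22].

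**Maxima.** The maximal points of a set (its Pareto front) were computed in time $O(n\log^{d-2}n)$ in 1975 [19]. This was improved to $O(n\log^{d-3}n\log\log n)$ in 1984 [16], and to $O(n\log^{d-3}n)$ expected time in 2011 [9].

### New results

Fix $d\ge4$.

**Theorem 1.** There is a constant $c=c(d)$ such that, for every integer $2\le b\le n$, orthogonal range reporting in $\mathbb R^d$ has a pointer machine structure of size $O(n(b\log n)^c)$ with query time

$$O\big(\log n\,(\log_b n)^{r-1}+k\big).$$

On the word RAM, with coordinates that fit in a word, size $n\log^{O(1)}n$ suffices for query time $O(L^r+k)$. Both structures can be built deterministically in time within the stated size bounds.

Take $b=\lfloor h^{1/(2c)}\rfloor$ and compare with (1). For $\log^{2c}n\le h\le n$, the optimal pointer machine query time with space $O(nh)$ is

$$\Theta\big(\log n\,(\log n/\log h)^{\lfloor d/2\rfloor-2}+k\big).$$

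The RAM bound is optimal for $d=5$ by [22]. In the setting of [17], Theorem 1 says that in even dimension $d\ge4$ an exact priority threshold can be added with no asymptotic slowdown.

**Theorem 2.** Dominance reporting in $\mathbb R^d$ has a structure of size $O(n\Lambda^r)$. Its query time is $O(\Lambda^r\log\log n+k)$ on the word RAM and $O(\Lambda^r\log n+k)$ on a pointer machine.

On a pointer machine this size is optimal up to a factor $(\log\log n)^{O(1)}$.

**Theorem 3.** Given $n$ points and $n$ queries in $\mathbb R^d$, we can decide for every query whether it dominates some point in total deterministic time $O(n\Lambda^r\log\log n)$ on the word RAM. The maxima of $n$ points can be computed in the same time. Input coordinates are used only in comparisons.

**Theorem 4.** Let $P,Q\subset\mathbb R^d$ with $|P|+|Q|=n$. If the bipartite graph $\{(p,q)\in P\times Q:p\le q\}$ contains no $K_{t,t}$, then it has $O(tn\Lambda^r)$ edges.

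These are the graphs of Ferrers dimension at most $d$, studied in [6]. Chazelle's point–box construction [11] (see [8]) gives $K_{2,2}$-free examples with $\Omega(nL^r)$ edges, so the exponent $r$ is optimal.

### The idea

Follow a query $q$ down a k-d tree, and consider a point $p\le q$. A range tree passes $p$ to a secondary structure as soon as it is separated from $q$ in one coordinate. We wait until it is separated in two. In the meantime, the cell of $q$ meets one of the $d$ axis-parallel lines through $p$. Waiting is therefore cheap if these lines meet few cells.

A k-d tree that isolates every point cannot have this property in general. However, we may stop cutting a cell once every query in it has enough output to pay for scanning the cell, as in filtering search [10]. Section 3 shows that this freedom is enough.

## 2. Preliminaries

For a set $S$ write $S[q]=\{p\in S:p\le q\}$. The word *poly* denotes a quantity bounded by $(b\log n)^{O(1)}$.

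**From boxes to dominance.** We recall the standard reduction. Store the points at the leaves of a balanced binary tree, ordered by first coordinate. A query interval selects a run of leaves. Runs of length at most one are handled directly. Otherwise, in each child of the run's lowest common ancestor, the interval is a one-sided constraint. Repeat with the next coordinate for the points of each node.

After reflections, this gives dominance instances of total size $O(n\log^dn)$. A box query becomes at most $2^d$ dominance queries with disjoint outputs, plus $O(1)$ predecessor and ancestor searches. The searches cost $O(\log n)$ on a pointer machine, and $O(L)$ on the RAM using fusion trees [15]. It therefore suffices to treat dominance.

**Rank space.** Let $U=b^H$ be the least power of $b$ with $U\ge2n+2$, so that $H=O(\log_bn)$. Put $[U]=\{0,\dots,U-1\}$. In each coordinate, sort the points, break ties arbitrarily, and assign them the values $2,4,\dots,2n$. Replace a query coordinate $q_j$ by $2|\{p:p_j\le q_j\}|+1$, using one predecessor search.

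This preserves dominance. From now on, points have distinct even values in each coordinate, and queries have odd values. Recursive subproblems keep the same $n$, $U$ and $H$.

**Cells.** A *cell* is a product $B=B_1\times\dots\times B_d$ of $b$-adic intervals of $[U]$. Its *shape* is the vector $(\ell_1(B),\dots,\ell_d(B))$ defined by $|B_j|=U/b^{\ell_j(B)}$. There are $(H+1)^d$ shapes, and the cells of one shape form a grid.

To *cut $B$ along $i$* is to divide $B_i$ into $b$ equal intervals. A *k-d tree* is obtained from the root cell $[U]^d$ by repeated cuts. We identify nodes with their cells. A node $B$ has depth $\sum_j\ell_j(B)\le dH$. Every node counts as its own ancestor and descendant.

Let $\tau$ be the time needed to choose among $b$ children. On a pointer machine $\tau=O(\log b)$, using a search tree. On the RAM we take $b$ to be a power of two, and then $\tau=O(1)$.

A point $p$ is *below $B$ in coordinate $j$* if $p_j<\min B_j$. It is *near $B$* if $p_j\in B_j$ for all but at most one $j$. We will use this observation repeatedly:

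$$\text{if } p\le q,\ q\in B \text{ and } p_j\notin B_j,\text{ then } p \text{ is below } B \text{ in coordinate } j.\tag{2}$$

An *$i$-line* is a line of $[U]^d$ parallel to axis $i$.

**Lemma 5.** Suppose that in a k-d tree, for each $i$, every $i$-line meets at most $M$ nodes that are cut along $i$. Then every axis-parallel line meets at most $1+bM$ leaves, and every point is near $O(H(1+bM))$ nodes.

*Proof.* The nodes meeting an $i$-line form a subtree that branches only at nodes cut along $i$. This subtree has at most $1+bM$ leaves and depth at most $dH$. A point is near a cell exactly when one of the $d$ axis-parallel lines through it meets the cell. ∎

## 3. Thin k-d trees

**Lemma 6.** Every set $P$ of $m\le n$ points in rank space has a k-d tree with $O(1+bHm)$ nodes and the following properties.

1. For each $i$, every $i$-line meets at most $(H+1)^d\log n$ nodes that are cut along $i$.
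2. For every leaf $z$, either $|P\cap z|\le1$, or more than $|P\cap z|/2$ points of $P$ are below $z$ in all coordinates.

We call it the *thin tree* of $P$. By property 2, a query $q\in z$ can scan $P\cap z$ in time $O(1+|P[q]|)$.

The labelling in the proof is the peeling procedure that Engel, Mitsis, Pelekis and Reiher [13] used to prove a projection inequality for antichains.

*Proof.* We build the tree one depth at a time. A node with at most one point becomes a leaf. Divide the other nodes $B$ of the current depth into *classes*, according to their shape and the value $\lfloor\log|P\cap B|\rfloor$. In each class, perform the following round for $i=1,\dots,d$ in turn:

> Group the still unlabelled cells by their sides in the coordinates other than $i$. In each group, give label $i$ to the cell that is lowest in coordinate $i$.

Cut every labelled cell along its label. This is possible because the cell contains two points, and they differ in every coordinate. Unlabelled cells become leaves. At most $m$ cells are cut at each depth, which gives the size bound.

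*Property 1.* A shape determines its depth, so there are at most $(H+1)^d\log n$ classes in the whole construction. The cells of one class that meet a given $i$-line have the same sides in all coordinates other than $i$. At most one of them receives label $i$.

*Property 2.* Let $z$ be a cell left unlabelled in its class, and put $z^{(d)}=z$. Suppose $z^{(i)}$ is unlabelled after round $i$. Let $z^{(i-1)}$ be the cell that was labelled in its group in that round. This cell was unlabelled after round $i-1$. It lies strictly lower than $z^{(i)}$ in coordinate $i$ and has the same other sides.

Applying this for $i=d,\dots,1$ gives a cell $z^{(0)}$ that is strictly lower than $z$ in every coordinate. It belongs to the same class as $z$, so it contains more than $|P\cap z|/2$ points. ∎

## 4. Optimal query time

### 4.1 Removing two dimensions

Let $T$ be the thin tree of $P$, where $|P|=m$. For a node $w$ with parent $v$, a leaf $z$, and coordinates $i<j$, define

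$$S_w^{ij}=\{p\in P: p\text{ is near }v\text{ and below }w\text{ in coordinates }i\text{ and }j\}.$$

For each coordinate $i$, define

$$R_z^{i}=\{p\in P: p\text{ is near }z\text{ and below }z\text{ in coordinate }i\}.$$

**Lemma 7.** These sets have total size $m\cdot\mathrm{poly}$ and can be computed in that time. Let $q$ be a query in leaf $z$. The sets $S_w^{ij}$ for $w$ on the path to $z$, the sets $R_z^i$, and $P\cap z$ are pairwise disjoint, and their union contains $P[q]$.

*Proof.* By Lemmas 5 and 6, each point is near poly nodes, and each node has at most $b$ children. This gives the size bound. A point near a node is also near its parent, so the sets can be computed by filtering from the root downwards.

The nodes of the query path that a point $p$ is near form a nonempty initial segment of the path. Suppose this segment ends at $v\ne z$, and let $w$ be the next node. Since $w$ differs from $v$ in one side, $p$ is outside $w$ in exactly two coordinates $i<j$. The only listed set that can contain $p$ is $S_w^{ij}$. By (2), it does so if $p\le q$.

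Otherwise $p$ is near $z$. Then either $p\in z$, or $p$ is outside $z$ in exactly one coordinate $i$. In the first case $p$ lies only in $P\cap z$. In the second it can lie only in $R_z^i$, and by (2) it does so if $p\le q$. ∎

For $q\in w$, every point of $S_w^{ij}$ satisfies the query in coordinates $i$ and $j$. Finding $S_w^{ij}[q]$ is thus a dominance query in dimension $d-2$. Similarly, finding $R_z^i[q]$ is a query in dimension $d-1$.

Store the nonempty sets recursively, and write the query time as $Q_d+O(k)$. The outputs are disjoint, and the leaf scan costs $O(1+k)$. Hence

$$Q_d=O\big(H\tau+H\,Q_{d-2}+Q_{d-1}\big).\tag{3}$$

This recurrence already halves the exponent. To match (1) exactly we need $Q_5=O(H\tau)$, so the three-dimensional searches along a path must share their work.

### 4.2 Three-dimensional queries along a path

The next lemma uses short conflict lists, as in shallow cuttings [1], and bridges between structures, as in fractional cascading [12].

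**Lemma 8.** Let $T$ be a rooted tree of depth $O(H)$ with at most $b$ children per node. Let each node $w$ carry a set $S_w$ of at most $n$ points in three-dimensional rank space, and put $N=|T|+\sum_w|S_w|$. In time and space $N\cdot\mathrm{poly}$ we can build a structure for the following query. Given $q$ and a downward path $w_0,\dots,w_e$ from the root, it reports $S_{w_0}[q],\dots,S_{w_e}[q]$ in time $O(H\tau+k)$, where $k$ is their total size.

*Proof.* Fix a threshold $t=O(\log^4n)$. We first build a structure that, in time $O(H\tau+t)$, either answers the query or correctly declares that $k>t$.

Let $A_w$ be the union of the sets at the ancestors of $w$, and $D_w$ the union of the sets at its descendants, both counted with multiplicity. Put

$$X_w=\{x\in[U]^3:|A_w[x]|\le t\}.$$

This set is closed downwards. Call a cell *mixed for $w$* if it meets both $X_w$ and its complement.

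**Nested trees.** If $B$ is mixed for $w$, its lowest corner is in $X_w$ and its highest corner is not. Move from the lowest corner to the highest by raising coordinates $1,2,3$ in this order. Exactly one of these three moves leaves $X_w$. Our rule is to cut $B$ along the direction $i$ of that move. Necessarily $|B_i|>1$.

Define a k-d tree $K_w$ as follows. Start with the tree of the parent of $w$, or with the single cell $[U]^3$ if $w$ is the root. Apply the rule to leaves mixed for $w$ until none remain. Call this *stage $w$*.

Fix a stage $w$, a shape and an $i$-line. Consider the cells of this shape that meet the line and are cut along $i$ in this stage. They have the same sides outside coordinate $i$. Their moves in direction $i$ therefore lie on one common $i$-line, and each move contains the last point of $X_w$ on that line. Distinct cells of one shape are disjoint, so there is at most one such cell.

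The tree $K_w$ results from $O(H)$ stages, and there are $O(H^3)$ shapes. So Lemma 5 applies to $K_w$ with $M=O(H^4)$.

**Pruning.** Call a cell *live for $w$* if some point of $D_w$ is near it, and *dead* otherwise. Liveness is preserved when the cell is replaced by its parent, and also when $w$ is replaced by its parent.

Let $K'_w$ consist of the root of $K_w$ and all children of its live nodes. We store only these pruned trees. By Lemma 5, $|K'_w|\le1+|D_w|\cdot\mathrm{poly}$. Since $\sum_w|D_w|=O(HN)$, their total size is $N\cdot\mathrm{poly}$.

A live leaf of $K'_w$ is a leaf of $K_w$, and so is not mixed. Every leaf $B$ of $K'_w$ is therefore of one of three kinds.

- **Deep:** $B$ is live and disjoint from $X_w$. We store only this fact.
- **Shallow:** $B$ is live and contained in $X_w$. We store the at most $t$ points of $A_w$ dominated by its highest corner.
- **Dead.** Take the points of $S_w$ that are below $B$ in at least two coordinates. Assign each to list $i$, for the first $i$ such that it is below $B$ in both coordinates other than $i$. Sort list $i$ by coordinate $i$, and store its first $t+1$ entries.

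If $B$ is dead, no point of $S_w$ is near it. By (2), for $q\in B$ the set $S_w[q]$ is then the disjoint union of the prefixes $p_i\le q_i$ of the three untruncated lists.

For each node $B$ of $K'_w$ and each child $w'$ of $w$, we store a *bridge* to the deepest ancestor of $B$ that belongs to $K'_{w'}$. This is well defined because $K_{w'}$ extends $K_w$.

**Locating the query.** Let $B^s$ be the leaf of $K'_{w_s}$ that contains $q$. Find $B^0$ by descending from the root. To find $B^{s+1}$, follow the bridge from $B^s$ and then descend.

We claim that there are at most $3H$ descending steps in total. If the bridge leads to a proper ancestor of $B^s$, that ancestor is dead for $w_{s+1}$, and no descent follows. So a descent can start only at $B^s$ itself, and only if $B^s$ is live for $w_{s+1}$. In that case $B^s$ is live for $w_s$, and hence is a leaf of $K_{w_s}$. The descent then uses only edges created in stage $w_{s+1}$.

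All descending steps are therefore distinct edges on the path of $q$ in $K_{w_e}$. This proves the claim, and all the $B^s$ are found in time $O(H\tau)$.

**Reporting.** If some $B^s$ is deep, declare $k>t$. Otherwise let $s^*$ be the last index for which $B^{s^*}$ is shallow, or $-1$ if there is none. If $s^*\ge0$, scanning the list of $B^{s^*}$ gives the answers for all $s\le s^*$.

For $s>s^*$ the leaf $B^s$ is dead, and we read the relevant prefixes of its three lists. We stop and declare $k>t$ as soon as $t+1$ answers have been found overall. Truncating the lists is thus harmless, and the total time is $O(H\tau+t)$.

**Removing the threshold.** Build this structure for $t=t_0,2t_0,4t_0,\dots$, where $t_0=\lceil H\tau\rceil$, up to the first value that is at least $\log^4n$. Try the thresholds in order, and keep only the output of the first successful attempt. An attempt after the first is made only when $k>t/2$. The costs therefore sum to $O(H\tau+k)$.

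If all attempts fail, then $k>\log^4n$. In that case query an ordinary range tree on each $S_{w_s}$. This takes time $O(H\log^3n+k)=O(k)$.

**Construction.** Generate each $K'_w$ from the root downwards, recording the stage in which each node is created. A live node is cut at the first stage on the path to $w$, from its creation onwards, for which it is mixed. If there is no such stage, it is a leaf.

Mixedness and liveness can be tested with poly range counting queries on the sets $S_{w'}$ and $D_w$. Each stored list can be found by binary search with range counting, followed by range reporting. Each bridge is found by one walk from a root. With ordinary range trees, all this takes poly time per stored node. ∎

### 4.3 Proof of Theorem 1

Lemma 8, applied to a one-node tree, gives $Q_3=O(H\tau)$.

For $d\in\{4,5\}$, use Lemma 7. For each pair $i<j$, store all the sets $S_w^{ij}$ in one structure from Lemma 8, with coordinates $i$ and $j$ deleted. When $d=4$, repeat one remaining coordinate to obtain three. Store the sets $R_z^i$ recursively. Then $Q_d=O(H\tau+Q_{d-1})$, so $Q_4$ and $Q_5$ are both $O(H\tau)$.

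For $d\ge6$, recurrence (3) gives by induction

$$Q_d=O\big(\tau H^{\lfloor d/2\rfloor-1}\big).$$

The recursion has constant depth, and each level multiplies the space and construction time by poly.

On a pointer machine, $\tau H=O(\log n)$ and $H=O(\log_bn)$. On the RAM, take $b=\Theta(\log n)$, so that $\tau=O(1)$ and $H=O(L)$. The reductions of Section 2 complete the proof. ∎

## 5. Removing two dimensions with little duplication

Lemma 7 may copy a point $\log^{\Theta(d)}n$ times. We now reduce this to $O(\Lambda)$. The point is to pay only the logarithm of the number of cells on a line. From here on $b=2$, so coordinates are $H$-bit strings with $H=O(\log n)$.

**Lemma 9.** Let $d\ge2$ and let $T$ be the thin tree of $P$. There is a family of *canonical subsets* of $P$, each tagged with two distinct coordinates, such that each point lies in $O(\Lambda)$ of them. Each query $q$ *selects* $O(\Lambda)$ of them, with the following properties.

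(a) If $q$ selects a set tagged $i,j$, then $p_i<q_i$ and $p_j<q_j$ for all its points $p$.

(b) Let $z$ be the leaf containing $q$. The selected sets are pairwise disjoint, are disjoint from $z$, and together contain $P[q]\setminus z$.

*Proof.*

**Windows.** For a node $v$ and an integer $g\ge0$, let $v^g$ be the deepest ancestor of $v$ whose depth is divisible by $2^g$. Define

$$\theta_j(v,g)=\ell_j(v^g)+2^g-1.$$

The node $v^{g+1}$ is an ancestor of $v^g$ at distance $0$ or $2^g$. Hence

$$0\le\theta_j(v,g+1)-\theta_j(v,g)\le2^g.\tag{4}$$

Both thresholds in (4) are unchanged if $v$ is replaced by $v^g$.

A *window* is a pair $(u,g)$, where $2^g\le H$ and $u$ is an internal node with $u^g=u$. Its nodes are the internal nodes $v$ with $v^g=u$. Equivalently, they are the internal descendants of $u$ at distance less than $2^g$. For a grid point $x\in u$, its *exit* is the first node on its path from $u$ that is not in the window.

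**Tubes.** Fix a window $(u,g)$ and a direction $i$. Two grid points of $u$ lie in the same *tube* if, for every $j\ne i$, their $j$-th coordinates agree in the first $\theta_j(u,g)$ bits. A prefix of length greater than $H$ means the whole coordinate. Let $J(x)$ be the $i$-th side of the exit of $x$, so that $x_i\in J(x)$.

*Claim.* Let $x$ and $y$ lie in one tube. If their paths part at a node of the window that is cut along $i$, then $J(x)\cap J(y)=\emptyset$. Otherwise $J(x)=J(y)$.

The first statement is immediate. If the paths do not part in the window, the exits coincide. Suppose they part at a window node $v$ cut along $j\ne i$. Then $x_j$ and $y_j$ first differ at bit $\ell_j(v)+1$, so $\ell_j(v)\ge\ell_j(u)+2^g-1$. Thus $v$ is at distance exactly $2^g-1$ from $u$. The two exits are its children, and they have the same $i$-th side. This proves the claim.

The values of $J$ on a tube are therefore equal or disjoint intervals. All of them occur along any one $i$-line through the tube, because two points of the tube with the same $i$-th coordinate have the same value of $J$. Distinct values come from disjoint exits, each containing a leaf that meets this line. By Lemmas 5 and 6, $J$ takes only $O(H^{d+1})$ values on a tube.

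For each tube that contains points of $P$, build a balanced binary tree on the distinct intervals $J(p)$, in increasing order. Its depth is $O(\log H)$. For a query $q$ in the tube, the intervals lying entirely below $q_i$ form a prefix of this order. That prefix is the disjoint union of the leaf sets of $O(\log H)$ nodes, which we call the *cover* of $q$.

**Canonical sets.** Consider such a tube, with window $(u,g)$ and direction $i$. Take a coordinate $j\ne i$ and an integer $s$ with

$$\theta_j(u,g)\le s<\min\{H,\theta_j(u,g+1)\}.$$

The *$(j,s)$-signature* of $x$ consists of the first $s$ bits of $x_j$, together with the first $\theta_a(u,g+1)$ bits of $x_a$ for every $a<j$ with $a\ne i$.

A canonical set is named by a tube, a node $\beta$ of the tube's binary tree, a pair $(j,s)$ as above, and a signature $\sigma$. It is tagged $i,j$. It consists of the points $p\in P$ in the tube such that:

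- $J(p)$ is a leaf under $\beta$;
- $p$ has $(j,s)$-signature $\sigma$;
- bit $s+1$ of $p_j$ is $0$.

A query $q$ in the tube selects this set if:

- $\beta$ belongs to the cover of $q$;
- $q$ has $(j,s)$-signature $\sigma$;
- bit $s+1$ of $q_j$ is $1$.

Property (a) follows directly from these conditions.

**Counting.** For fixed $g$, a point or query lies in $O(H/2^g)$ windows, and in $d$ tubes of each. In each tube it has $O(\log H)$ choices of $\beta$. By (4) it has $O(2^g)$ choices of $(j,s)$, and its signature is then determined. There are $O(\log H)$ values of $g$. The total is $O(H\log^2H)=O(\Lambda)$.

**Property (b).** Suppose $p$ lies in a set selected by $q$. Then $J(p)\ne J(q)$. By the claim, the paths of $p$ and $q$ part at a node of that set's window, and this node is cut along the direction of the tube. In particular $p\notin z$.

Now fix any $p\in P\setminus z$. Let its path part from that of $q$ at the node $v$, cut along $i$. By the previous paragraph, we need only consider tubes of direction $i$ in the windows $(v^g,g)$.

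Let $\lambda_j$ be the length of the longest common prefix of $p_j$ and $q_j$. Their parities differ, so $\lambda_j<H$. Call $g$ *good* if

$$\lambda_j\ge\theta_j(v,g)\quad\text{for all } j\ne i.$$

The value $0$ is good, because $p,q\in v$. By (4), the good values form an initial segment. A good $g$ satisfies $2^g-1<H$, so $(v^g,g)$ is a window. The points $p$ and $q$ share a tube of direction $i$ in the window $(v^g,g)$ exactly when $g$ is good.

For a good $g$, the range of $s$ and the conditions on signatures and bits together say exactly that

$$p_j<q_j,\qquad s=\lambda_j<\theta_j(v,g+1),\qquad \lambda_a\ge\theta_a(v,g+1)\ \text{ for all } a<j,\ a\ne i.$$

So $g$ must be the last good value, $j$ must be the least coordinate witnessing that $g+1$ is not good, and $s$ must equal $\lambda_j$. At most one node of the cover of $q$ lies above $J(p)$. Hence $p$ lies in at most one selected set.

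If $p\le q$, these choices of $g$, $j$ and $s$ satisfy the displayed conditions. By the claim, $J(p)$ is disjoint from $J(q)$. Since $p_i<q_i$, the interval $J(p)$ lies entirely below $q_i$, and so it lies under a node of the cover. Thus $p$ lies in a selected set. ∎

**Computing the selection.** Store the path of $q$, with the shapes of its nodes, in an array. Every tube and every canonical set has a name of $O(\log n)$ bits. Given the path and $\beta$, a name is computed in constant time by shifts and masks. Store only the nonempty tubes and sets, using static perfect hashing [14]. Each cover takes $O(\log H)$ time to find, so the whole selection takes $O(\Lambda)$ time on the RAM.

On a pointer machine, represent prefixes by numbered nodes of one binary trie on $[U]$, and replace hashing by search trees. This costs $O(\log n)$ per name.

## 6. Proofs of Theorems 2–4

Each proof applies Lemma 9 exactly $r$ times, which leaves dimension two or three.

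### Proof of Theorem 2

In dimension at most three, dominance reporting has linear-size structures. Their query time is $O(\log n+k)$ on a pointer machine [1] and $O(\log\log U+k)$ on the word RAM [1, 7] (see [9, §3]).

In higher dimension, store the thin tree with the points of each leaf. Store each canonical set recursively, with its two tagged coordinates deleted. A query scans its leaf and queries the sets it selects. By Lemma 9 it reports each point of $P[q]$ exactly once.

Each level of recursion multiplies the total number of stored points by $O(\Lambda)$. It also multiplies the number of subqueries by $O(\Lambda)$. By Lemma 6, a leaf scan costs $O(1)$ plus a constant times the output size of its subquery. The outputs of the subqueries on one level are disjoint, so the output-dependent costs sum to $O(k)$.

The size is therefore $O(n\Lambda^r)$. The query time is $O(\Lambda^r\log\log n+k)$ on the RAM and $O(\Lambda^r\log n+k)$ on a pointer machine. ∎

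### Proof of Theorem 3

Convert to rank space by comparison sorting, in time $O(n\log n)$. All later sorting is on keys of $O(\log n)$ bits. For it we use Han's deterministic algorithm [18], which sorts $m$ integers in time $O(m\log\log m)$.

Consider an instance with $m$ points and queries in total, in dimension at least four. Each depth of the thin tree can be built with $O(1)$ sorts. Building the tree and computing all paths therefore takes time $O(mH\log\log n)$.

If the leaf of a query contains at least two points, the answer is yes by Lemma 6. Otherwise we test the leaf's point, if it has one.

Next, list the $O(mH)$ triples $(\text{tube},J(x),x)$ over all points and queries $x$. Sort them, and build the binary trees of the tubes. Then list the $O(m\Lambda)$ pairs consisting of the name of a canonical set and either a point in it or a query selecting it. Sorting these pairs produces instances in two fewer dimensions, of total size $O(m\Lambda)$. The time spent is $O(m\Lambda\log\log n)$. By Lemma 9, a query dominates a point outside its leaf exactly when it receives a yes in one of these instances.

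An instance of size $m$ in dimension at most three is solved in time $O(m\log\log n)$ by the standard sweep. Reduce to the instance's own ranks and sweep the last coordinate. Maintain the staircase of minimal projected points in a van Emde Boas tree. Each point is inserted and deleted at most once, and each query needs one predecessor search.

Summing over the levels gives time $O(n\Lambda^r\log\log n)$.

For maxima, remove duplicates and reflect the points, so that we seek minima. In each coordinate, break ties by the lexicographic order of the points. For distinct points, $p\le p'$ then holds exactly when every rank of $p$ is smaller than the corresponding rank of $p'$. Thus $p'$ is minimal exactly when the rank-space query $p'-(1,\dots,1)$ dominates no point. ∎

### Proof of Theorem 4

In dimension at most three, a $K_{t,t}$-free dominance graph on $m$ vertices has $O(tm)$ edges [6].

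In higher dimension, first count the edges with both ends in one leaf $z$ of the thin tree. If $|P\cap z|<2t$, each query in $z$ has fewer than $2t$ such edges. Otherwise Lemma 6 gives more than $t$ points that are adjacent to every query in $z$. Then $z$ contains fewer than $t$ queries, so each point in $z$ has fewer than $t$ such edges. These edges number $O(tm)$ in total.

Every other edge joins a point of a canonical set to a query that selects this set. By Lemma 9(a), the subgraph induced by a canonical set and the queries selecting it is a dominance graph in two fewer dimensions. It is again $K_{t,t}$-free. These subgraphs have $O(m\Lambda)$ vertices in total, and induction gives $O(tn\Lambda^r)$ edges. ∎

## 7. Open questions

We have not optimized the space exponent $c(d)$ in Theorem 1. It remains open whether optimal query time and optimal space can be achieved together. For $d\ge6$, optimality of the RAM query time also remains open, because the lower bound (1) applies only to pointer machines.
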